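\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Prob}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\newcommand{\TV}{d_{\mathrm{TV}}}
\newcommand{\Gin}{G^{\mathrm{in}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\title[Classical sampling of the percolation spectrum]{Bounded entanglement and classical sampling of the Fourier spectrum in planar percolation}
\author{Claude}
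\date{Autonomous unpublished manuscript}
\setlist{itemsep=3pt,topsep=5pt}
\begin{document}
\begin{abstract}
A quantum computer can draw the spectral sample of a percolation crossing in polynomial time. Garban, Pete and Schramm asked whether an efficient classical algorithm exists. We prove that it does. For a rectangle of side $R$, the spectral law can be sampled within total variation distance $\delta$ in time polynomial in $R$ and $1/\delta$. Its occupied-cell pattern on an $N\times N$ grid can be sampled from a number of crossing evaluations that is polynomial in $N$ and $1/\delta$ and does not depend on $R$. Both results hold for critical bonds on the square lattice and for critical and near-critical sites on the triangular lattice. They rest on a structural theorem: across any polygonal cut with a bounded number of sides, the crossing function is within $\delta$ in $L^2$ of a kernel of rank $\delta^{-O(1)}$, uniformly in the mesh. In particular, the parts of the spectral sample on the two sides of the cut have bounded mutual information. The proof combines an exponential tail for the dyadic tree traced by the spectral sample along a line with a trace-norm estimate for connectivity across an averaged neighborhood of the cut.
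\end{abstract}
\maketitle

\section{Introduction}

The squared Fourier coefficients of a crossing function define a random set, the spectral sample \cite{BKS}. It governs the noise sensitivity and the dynamics of critical percolation \cite{GPS}. Unlike the pivotal set, it is not read off from a percolation configuration: each of its probabilities is the square of a signed sum over all configurations. We prove that a classical computer can nevertheless sample it in polynomial time. The reason is that a crossing function has bounded entanglement across a straight cut, however many lattice edges the cut meets.

This answers the computational problem that closes \cite[Section~11]{GPS}, posed in 2008: find an efficient way to sample the percolation spectrum, or prove that there is none. As recorded there, following a remark of Kalai, the quantum Fourier sampling algorithm of Bernstein and Vazirani \cite{BV} does so in polynomial time. For a general Boolean function given by an oracle, classical Fourier sampling needs exponentially many queries \cite{AA}. Sampling here means sampling within a prescribed total variation error, at a cost polynomial in the reciprocal of that error. We do not claim exact sampling or a small exponent.

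\subsection{The spectral sample and its simulation}

Let $X_i$, $i\in V$, be independent bits with parameters $p_i\in(0,1)$. Put
\[
 \chi_i=\frac{X_i-p_i}{\sqrt{p_i(1-p_i)}},\qquad
 \widehat f(S)=\E\Bigl[f\prod_{i\in S}\chi_i\Bigr].
\]
If $f\ne0$, its spectral sample $\cS_f$ equals $S$ with probability $\widehat f(S)^2/\|f\|_2^2$.

Fix $\kappa\ge1$, $p_0\in(0,1/2]$ and $\varepsilon\in(0,1/2)$. Let $Q$ be an axis-parallel rectangle whose sides have lengths $R$ and $R'\in[R/\kappa,R]$, with $R$ above a fixed lattice cutoff. Let $f$ be $1$ if $Q$ has an open left--right crossing and $-1$ otherwise, in the tile convention of \cite[Section~2.1]{GPS}. A coordinate is identified with the center of its tile. We treat the two regimes considered by Shmalo \cite{Sh}:
\begin{enumerate}[label=(\roman*)]
\item bond percolation on $\mathbb Z^2$ at $p=1/2$;
\item site percolation on the triangular lattice with all $p_i\in[p_*,1-p_*]$, where $p_0\le p_*\le1/2$ and $R$ is at most the characteristic length $L_\varepsilon(p_*)$ of \cite{Nolin}.
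\end{enumerate}
Since $L_\varepsilon(1/2)=\infty$, regime (ii) contains the critical triangular model. Constants in this introduction depend only on $\kappa,p_0,\varepsilon$, unless another dependence is stated.

\begin{theorem}[Classical sampling]\label{thm:main}
In both regimes there is a classical randomized algorithm which, given $Q$, the parameters and $\delta\in(0,1/2)$, performs at most $(R/\delta)^C$ operations and outputs a set whose law is within total variation distance $\delta$ of the law of $\cS_f$.
\end{theorem}

For rational input the bit complexity is also polynomial; see the end of Section~\ref{sec:sweep}. The direct transfer-matrix method has cost exponential in $R$. Listing the large coefficients does not help either: the spectral entropy has the order of the total influence, which is $R^{3/4+o(1)}$ on the triangular lattice \cite[Theorem~1.1]{Sh}.

The stated purpose of the question in \cite{GPS} was to make pictures of the spectral sample. Divide $Q$ into $N\times N$ congruent cells, closed on the left and below, and extend the outermost cells to cover the plane. Let $Z_N(S)$ be the set of cells that meet $S$.

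\begin{theorem}[Sampling at each resolution]\label{thm:scales}
In both regimes, for every $N\ge1$ and $\delta\in(0,1/2)$, the pattern $Z_N(\cS_f)$ can be sampled classically within total variation distance $\delta$ using at most $(N/\delta)^C$ evaluations of $f$. The total number of operations is at most $R^2(N/\delta)^C$.
\end{theorem}

A picture at fixed resolution and accuracy thus costs a bounded number of ordinary percolation simulations, however fine the mesh.

\subsection{Rank across a cut}

For $A\subseteq V$, regard $f(X_A,X_{V\setminus A})$ as the kernel of an operator between the two $L^2$ spaces. Let $\sigma_1\ge\sigma_2\ge\cdots$ be its singular values, so that $\sum_j\sigma_j^2=\|f\|_2^2$. By the Eckart--Young theorem,
\begin{equation}\label{eq:tail}
 e_A(f,D):=\sum_{j>D}\sigma_j^2
 =\min_{u_j,v_j}\Bigl\|f-\sum_{j=1}^D u_j(X_A)v_j(X_{V\setminus A})\Bigr\|_2^2 .
\end{equation}
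Call $A$ a \emph{$k$-sided cut} if it is the set of coordinates inside a simple polygon with at most $k$ sides whose boundary passes through no tile center. The polygon need not lie in $Q$. In particular, a half-plane gives a three-sided cut.

\begin{theorem}[Power-law decay across a cut]\label{thm:rank}
For every $k$ there are $C_k,\gamma_k>0$ such that, in both regimes, every $k$-sided cut $A$ satisfies
\begin{equation}\label{eq:rank}
 e_A(f,D)\le C_kD^{-\gamma_k}\qquad(D\ge1).
\end{equation}
The constants do not depend on $R$, on the position of the cut, or on the parameter profile.
\end{theorem}

The closest earlier result is the gluing theorem of Schramm and Smirnov \cite[Proposition~4.1]{SS}. It predicts a crossing, up to any fixed error, from finitely many crossings on the two sides of a curve, with their number independent of the mesh. It therefore makes $e_A(f,D)$ uniformly small for large $D$, but it states no rate. The rate is essential here, because the algorithm passes through order $R^2$ cuts and can afford only a polynomially small error at each one.

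Write $H$ for Shannon entropy in bits.

\begin{corollary}[Bounded entanglement]\label{cor:information}
For every $k$-sided cut $A$,
\[
 H(\cS_f\cap A)+H(\cS_f\setminus A)-H(\cS_f)
 \le\sum_j\sigma_j^2\log_2\frac1{\sigma_j^2}\le C'_k .
\]
\end{corollary}

The middle expression is the entanglement entropy of $f$ across the cut. Thus the entropy of the spectral sample grows as a power of $R$, while its two halves share only $O(1)$ bits.

\begin{corollary}[Matrix product formula]\label{cor:matrix}
List $V=\{1,\ldots,n\}$ row by row. In $(R/\delta)^C$ operations one can compute real matrices $U_i(0),U_i(1)$, $i\in V$, such that with probability at least $1-\delta$, for one choice of a common sign,
\[
 \sum_{S\subseteq V}\Bigl(\widehat f(S)\pm U_1(\one_{\{1\in S\}})\cdots U_n(\one_{\{n\in S\}})\Bigr)^2\le\delta^2 .
\]
With the same cost and confidence, $H(\cS_f)$ can be computed within additive error $\delta$.
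\end{corollary}

Proposition~\ref{prop:radial} extends Theorem~\ref{thm:main} to the one-arm event, whose spectrum controls exceptional times in dynamical percolation.

\subsection{The two estimates along a cut}

The first estimate says that the spectral sample seldom comes close to a line. Consider the dyadic intervals of the line that have a spectral point within a fixed multiple of their length. They form a tree. Since the four-arm exponent exceeds one, the size of this tree has an exponential tail, uniformly in $R$.

The second estimate concerns the Fourier terms with a prescribed tree of size $m$. Their sum does not depend on a neighborhood of the line made of $O(m)$ squares. Averaging over this neighborhood amounts to drawing one configuration in it and showing that configuration to both sides. Typically only $O(m)$ of its clusters reach from the line to the edge of the neighborhood. By planarity, one side can tell the other how it joins these clusters in $O(m)$ bits. The sum therefore has trace norm at most $C^m$. Balancing $C^m$ against the exponential tail gives \eqref{eq:rank}.

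Resampling a thin neighborhood of a curve, with the four-arm exponent controlling the error, is a step in \cite{SS}. Our tail bound adapts the annulus structures of \cite[Section~4]{GPS} to a line, in the language of guards used in \cite[Lemma~6.2]{Sh}. Bounding a factorization norm by a protocol with shared randomness is standard in communication complexity \cite{LS}. The passage from low cut rank to matrix product approximation and classical simulation is also known \cite{Vidal,VC,Os}. The sweep we use is a Monte Carlo form of the tomography procedures in \cite{Cramer} and \cite[Appendix~B]{BBK}, with evaluations of $f$ in place of copies of a quantum state. The main new input is Theorem~\ref{thm:rank}.

Section~\ref{sec:sweep} gives the algorithm on a general product space. Sections~\ref{sec:tree} and~\ref{sec:trace} prove the two estimates under abstract arm hypotheses, which Section~\ref{sec:inputs} verifies. Section~\ref{sec:proofs} deduces the sampling and information statements, and Section~\ref{sec:scope} lists what remains open.

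\section{Sampling under low cut rank}\label{sec:sweep}

Let $\Omega_1,\ldots,\Omega_n$ be probability spaces with $q$ points each, all of positive mass. Let $u_{i,0}=1,u_{i,1},\ldots,u_{i,q-1}$ be an orthonormal basis of $L^2(\Omega_i)$. For a real function $F$ on the product, write $\widehat F(s)$, $s=(s_1,\ldots,s_n)$, for its coefficients in the product basis. If $F\ne0$, put $\nu_F(s)=\widehat F(s)^2/\|F\|_2^2$. Let $e_i(F,D)$ be the quantity \eqref{eq:tail} for $A=\{1,\ldots,i\}$.

\begin{proposition}[One sweep]\label{prop:sweep}
Suppose that $F\ne0$ and $|F|\le1$, and let $D,T$ be positive integers. Using $2nT$ evaluations of $F$ and a number of further operations polynomial in $n,q,D,T$, one can construct a random function $\varphi$ of norm one, in the form
\begin{equation}\label{eq:mps}
 \widehat\varphi(s)=U_1(s_1)\cdots U_n(s_n)
\end{equation}
with matrices of size at most $D\times D$, such that
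\begin{equation}\label{eq:sweep}
 \E\bigl[\|F\|_2^2-\langle F,\varphi\rangle^2\bigr]
 \le\Delta:=\sum_{i<n}e_i(F,D)+2nqD^{3/2}T^{-1/2}.
\end{equation}
The law $\nu_\varphi$ can be sampled in $O(nqD^2)$ operations, and $\E\,\TV(\nu_\varphi,\nu_F)\le\sqrt\Delta/\|F\|_2$.
\end{proposition}
\begin{proof}
Put $d_0=d_n=1$ and $d_i=\min\{D,qd_{i-1}\}$ for $0<i<n$. We build columns $\varphi^i$ of $d_i$ orthonormal functions of the first $i$ variables, starting from $\varphi^0=1$.

Given $\varphi^{i-1}$, stack the columns $u_{i,s}\varphi^{i-1}$, $0\le s<q$, into a column $\psi$ of $qd_{i-1}$ orthonormal functions. Let $x,x'$ be samples of the first $i$ variables and $y$ a sample of the others, all independent. Define
\[
 \Gamma=\E\bigl[F(x,y)F(x',y)\,\psi(x)\psi(x')^{\mathsf T}\bigr].
\]
Average $T$ fresh copies of the matrix in brackets and symmetrize, to obtain $\widetilde\Gamma$. That matrix has expected squared Frobenius norm at most $(\E|\psi|^2)^2\le(qD)^2$. Hence $\zeta=\|\widetilde\Gamma-\Gamma\|_{\mathrm F}$ has conditional mean at most $qDT^{-1/2}$. Let the columns of $U_i$ be $d_i$ leading orthonormal eigenvectors of $\widetilde\Gamma$, and put $\varphi^i=U_i^{\mathsf T}\psi$. The output is $\varphi=\varphi^n$.

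Let $P_i$ project the first $i$ variables onto the span of $\varphi^i$ and act as the identity on the others. Then
\[
 \|P_{i-1}F\|_2^2=\tr\Gamma,\qquad \|P_iF\|_2^2=\tr(U_i^{\mathsf T}\Gamma U_i).
\]
Every matrix $U$ with $d_i$ orthonormal columns satisfies $|\tr(U^{\mathsf T}(\widetilde\Gamma-\Gamma)U)|\le\sqrt D\,\zeta$. Comparing $U_i$ with the leading eigenvectors of $\Gamma$ therefore gives
\begin{equation}\label{eq:steploss}
 \|P_{i-1}F\|_2^2-\|P_iF\|_2^2\le\sum_{j>d_i}\lambda_j(\Gamma)+2\sqrt D\,\zeta,
\end{equation}
where the eigenvalues are listed in decreasing order. If $\mathsf F$ is the operator with kernel $F(x,y)$, then $\Gamma$ is the compression of $\mathsf F\mathsf F^*$ to the span of $\psi$. By the min--max principle, the sum in \eqref{eq:steploss} is at most $e_i(F,D)$ when $d_i=D$. It is empty when $d_i=qd_{i-1}$. It vanishes when $i=n$, since $\Gamma$ then has rank at most one. Summing \eqref{eq:steploss} proves \eqref{eq:sweep}.

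Split $U_i$ into $q$ blocks $U_i(s)$ of size $d_{i-1}\times d_i$. Expanding the recursion gives \eqref{eq:mps}. Since $\sum_sU_i(s)^{\mathsf T}U_i(s)=\Id$, the $\nu_\varphi$-probability of a suffix $(s_i,\ldots,s_n)$ is $|U_i(s_i)\cdots U_n(s_n)|^2$. We can thus draw $s_n,s_{n-1},\ldots,s_1$ from their successive conditional laws.

Finally, unit vectors $a,b$ satisfy
\[
 \tfrac12\sum_s|a_s^2-b_s^2|\le\tfrac12|a-b|\,|a+b|=\sqrt{1-\langle a,b\rangle^2}.
\]
Jensen's inequality gives the total variation bound.
\end{proof}

A whole cell of the grid has too many configurations to serve as one of the spaces $\Omega_i$. The next lemma replaces it by a short random list.

\begin{lemma}[Reduction of the alphabet]\label{lem:alphabet}
Let $f$ take values in $\{-1,1\}$, and partition its coordinates into blocks $V_1,\ldots,V_n$. Put $Z=\{i:\cS_f\cap V_i\ne\varnothing\}$. Draw independent configurations $X_i^1,\ldots,X_i^q$ of each block, and define
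\[
 F(a_1,\ldots,a_n)=f(X_1^{a_1},\ldots,X_n^{a_n})
\]
on $\{1,\ldots,q\}^n$ with the uniform measure. Draw $s$ from $\nu_F$ and put $Y=\{i:s_i\ne0\}$. Then
\[
 \E\,e_i(F,D)\le e_{V_1\cup\dots\cup V_i}(f,D),
\]
and the unconditional law of $Y$ is within total variation distance $n/q$ of the law of $Z$.
\end{lemma}
\begin{proof}
For fixed $a$, the configuration $(X_1^{a_1},\ldots,X_n^{a_n})$ has the original law. Restricting a best rank-$D$ approximation of $f$ to the lists therefore preserves its mean squared error, and it does not increase the rank. This proves the first assertion.

For $B\subseteq\{1,\ldots,n\}$, Parseval's identity gives $\Prob(Y\subseteq B)=\E[F(a)F(a')]$, where $a$ is uniform and $a'$ is obtained by resampling it outside $B$. Let $B'$ be the set of $i\notin B$ with $a_i=a_i'$. Given $a,a'$, the two configurations agree on the blocks in $B\cup B'$ and are independent on the others. Hence
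\[
 \Prob(Y\subseteq B)=\Prob(Z\subseteq B\cup B'),
\]
with $B'$ independent of $Z$. Each $i\notin B$ lies in $B'$ independently with probability $1/q$. Thus $Y$ has the law of $Z$ after each element is deleted independently with probability $1/q$.
\end{proof}

\subsection*{Finite precision}
The proof of Proposition~\ref{prop:sweep} uses only that $U_i$ has orthonormal columns and nearly maximizes $\tr(U_i^{\mathsf T}\widetilde\Gamma U_i)$. A deficit $T^{-1/2}$ in this maximum adds $nT^{-1/2}$ to $\Delta$, and no spectral gap is needed. A rational $U_i$ of this quality is obtained in polynomial time by approximate diagonalization, followed by factoring into Householder reflections and rounding their normal vectors. With Walsh bases, all remaining quantities are rationals of polynomial length. Rounding the values of biased characters and the coin probabilities to polynomially many digits adds an exponentially small error.

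\section{Spectral sets near a line}\label{sec:tree}

\subsection{Networks and guards}

All distances and lengths below use the $\ell^\infty$ norm, and $B(z,r)$ is the closed square of radius $r$ about $z$. We view bond percolation as site percolation by placing a random vertex at the midpoint of each edge of $\mathbb Z^2$ and declaring the original vertices open. Both lattices are then plane graphs with straight edges of length at most one.

A \emph{network of size $R\ge1$} is a subgraph $G$ of one of these lattices, contained in a square $B(o,R)$, with independent states and two terminal vertex sets $\partial_1,\partial_2$. Its random vertices form $V$. A \emph{connection function} is a function $f$ with $|f|\le1$ that depends only on whether an open path of $G$ joins $\partial_1$ to $\partial_2$. Let $\mu$ give mass $\widehat f(S)^2$ to each $S\subseteq V$; its total mass is at most one. Write $\E_J$ for averaging over the coordinates in $J$. This projection keeps exactly the Fourier supports that avoid $J$.

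Put $J(z,r)=V\cap B(z,r)$. A configuration on $J(z,t)\setminus J(z,r)$ is a \emph{guard} if it makes $f$ independent of $J(z,r)$, whatever the states outside $J(z,t)$. Let $\beta(z;r,t)$ be the probability that the configuration on this annulus is not a guard. We use the following hypotheses, with fixed $C_0\ge1$, $0<\eta\le1$ and an integer $b\ge1$.
\begin{enumerate}[label=(H\arabic*)]
\item For all $z$ and $1\le r<t$, an open path of $G$ joins $B(z,r)$ to the complement of $B(z,t)$ with probability at most $C_0(r/t)^\eta$.
\item There is a set $\Sigma$ of at most $b$ points such that $\beta(z;r,t)\le C_0(r/t)^{1+\eta}$ whenever $1\le r<t\le\dist(z,\Sigma)$.
\item $\dist(\partial_1,\partial_2)\ge R/C_0$.
\end{enumerate}
Throughout this section and the next, (H1) and (H2) are assumed, and constants depend only on $C_0,\eta,b$ unless stated otherwise. Fix $M\ge4$ with
\begin{equation}\label{eq:M}
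 C_0\bigl(2/(M-1)\bigr)^\eta\le1/8.
\end{equation}

The following variant of \cite[Lemma~4.3]{GPS} and \cite[Lemma~6.2]{Sh} allows several guards for one block.

\begin{lemma}[Independent guards]\label{lem:guards}
Let $J_1,\ldots,J_n\subseteq V$. Suppose that events $E_1,\ldots,E_l$ depend on pairwise disjoint sets of coordinates, all disjoint from $\bigcup_aJ_a$. Suppose also that for each $j$ there is an $a$ such that $f\one_{E_j}$ does not depend on $J_a$. Then
\[
 \mu(S\cap J_a\ne\varnothing\text{ for all }a)\le\prod_j\Prob(E_j^c).
\]
\end{lemma}
\begin{proof}
The left side is $\|Pf\|_2^2$, where $P=\prod_a(\Id-\E_{J_a})$. The factors of $P$ commute with one another and with multiplication by each $\one_{E_j}$. Thus $\one_{E_j}Pf=P(f\one_{E_j})=0$. It follows that $Pf=P(f\prod_j\one_{E_j^c})$. Now use that $P$ is a contraction, that $|f|\le1$, and that the events are independent.
\end{proof}

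Let $\rho$ be the power of two in $(2R,4R]$. Fix a half-open segment of length $\rho$, in any direction. An \emph{interval} means one of its half-open dyadic subintervals of length at least one. An interval of length $\rho2^{-h}$ has depth $h$. For an interval $I$ with center $z_I$, put $J_I=J(z_I,M|I|)$, and define
\[
 \cT(S)=\{I:S\cap J_I\ne\varnothing\}.
\]
Since $J_{I'}\subseteq J_I$ for $I'\subseteq I$, this is a rooted binary tree, possibly empty. Let $\cT_h(S)$ consist of its members of depth at most $h$.

\begin{proposition}[Exponential tail]\label{prop:tree}
For every integer $m\ge0$,
\[
 \mu(|\cT(S)|>m)\le CR^{4b}2^{-cm}.
\]
If \textup{(H3)} holds, the factor $R^{4b}$ can be omitted.
\end{proposition}

We shall extract from a large tree a well-separated family of intervals with large weight, and then sum over such families.

\subsection{Separated families}

Let $\Lambda\ge4M$ be a power of two, to be chosen later. Let $\cL=\{I_1,\ldots,I_n\}$, $n\ge1$, be a family of intervals, with centers $z_1,\ldots,z_n$ in order along the line. Write $s_a=|I_a|$, and write $g_a=|z_{a+1}-z_a|$ for the gaps. The family is \emph{separated} if $g_a\ge\Lambda\max\{s_a,s_{a+1}\}$ for all $a<n$. Its \emph{weight} is
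\begin{equation}\label{eq:weight}
 w(\cL)=\frac{\rho}{s_1}\prod_{a<n}\frac{g_a}{s_{a+1}}
 =\frac{\rho}{s_n}\prod_{a<n}\frac{g_a}{s_a}\ \ge\ \Lambda^{n-1}.
\end{equation}

For $0<s<\rho$, take the points $z_a$ with $s_a\le s$, and join $z_a$ to $z_{a+1}$ when $g_a\le s$. By separation, both ends of such a gap are present. Call the components \emph{$s$-groups}, and write $d_K$ for the diameter of a group $K$. The number of $s$-groups is $\#\{a:s_a\le s\}-\#\{a:g_a\le s\}$, and their diameters sum to $\sum_{a:g_a\le s}g_a$. Integration gives
\begin{equation}\label{eq:integrals}
 \int_0^\rho\#\{s\text{-groups}\}\,\frac{ds}s=\ln w(\cL),\qquad
 \int_0^\rho\sum_{s\text{-groups }K}\frac{d_K}s\,\frac{ds}s\le n-1.
\end{equation}

\begin{lemma}[Extraction]\label{lem:extract}
Every nonempty set $\tau$ of intervals contains a separated family $\cL$ with
\[
 |\tau|-1\le(2\Lambda+3)\log_2w(\cL).
\]
\end{lemma}
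\begin{proof}
Scan $\tau$ in order of nondecreasing length. Select $I$ unless a previously selected center lies at distance less than $\Lambda|I|$ from $z_I$. The selected family $\cL$ is separated. For each $I\in\tau$ there is an $a$ with $s_a\le|I|$ and $|z_a-z_I|<\Lambda|I|$.

Fix a dyadic length $\lambda<\rho$ and $s\in[\lambda,2\lambda)$. Every member of $\tau$ of length $\lambda$ has its center within $\Lambda\lambda$ of some $s$-group $K$. A given group accounts for at most $d_K/\lambda+2\Lambda+1\le2d_K/s+2\Lambda+1$ such centers. Sum over $K$, integrate against $ds/s$, and sum over $\lambda$. By \eqref{eq:integrals},
\[
 (|\tau|-1)\ln2\le2(n-1)+(2\Lambda+1)\ln w(\cL).
\]
Finally, $n-1\le\ln w(\cL)$ by \eqref{eq:weight}.
\end{proof}

\begin{lemma}[Cost of a family]\label{lem:cost}
If $\cL$ is separated and has $n$ members, all of depth at most $h$, then
\[
 \mu(\cL\subseteq\cT(S))\le C_1^n\,16^{bh}\,w(\cL)^{-1-\eta},
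 \qquad C_1=(64eC_0M^2)^2.
\]
In particular, $C_1$ does not depend on $\Lambda$.
\end{lemma}
\begin{proof}
Consider all sets $K$ that are $s$-groups for some $s$. Any two are nested or disjoint, so there are fewer than $2n$ of them. The set $K$ is an $s$-group exactly for $u_K\le s<v_K$. Here $u_K=s_a$ if $K=\{z_a\}$, and otherwise $u_K$ is the largest gap inside $K$. The number $v_K$ is the minimum of $\rho$ and the gaps adjacent to $K$. Note that $s_a\le u_K$ whenever $z_a\in K$. Let $z_K$ be the first point of $K$, and put
\[
 u'_K=\max\{u_K,d_K\},\qquad v'_K=\min\{v_K,\dist(z_K,\Sigma)\}.
\]
When $2Mu'_K<v'_K/4$, assign to $K$ the annulus
\[
 B(z_K,v'_K/4)\setminus B(z_K,2Mu'_K).
\]

These annuli avoid all the blocks $J_{I_a}$. If $z_a\in K$, the block lies within $d_K+Mu_K\le2Mu'_K$ of $z_K$, hence in the inner square. If $z_a\notin K$, then $|z_a-z_K|\ge\max\{v_K,4Ms_a\}$, and the block misses the outer square.

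The annuli are also pairwise disjoint. If $K\cap K'=\varnothing$, then $|z_K-z_{K'}|\ge\max\{v_K,v_{K'}\}$, so the outer squares are disjoint. If $K'\subsetneq K$, some gap adjacent to $K'$ lies inside $K$, so $v_{K'}\le u_K$. The outer square of $K'$ then lies in $B(z_K,d_K+u_K/4)$, which is contained in the inner square of $K$.

Let $\ell_K$ be the $ds/s$-measure of $[u'_K,v'_K)$, with $\ell_K=0$ if this set is empty. By (H2), the annulus of $K$ fails to be a guard with probability at most $64C_0M^2e^{-(1+\eta)\ell_K}$. If $K$ has no annulus, then $e^{\ell_K}\le8M$ and this expression is at least one. Lemma~\ref{lem:guards} gives
\begin{equation}\label{eq:annuli}
 \mu(\cL\subseteq\cT(S))\le(64C_0M^2)^{2n}\exp\Bigl\{-(1+\eta)\sum_K\ell_K\Bigr\}.
\end{equation}

A scale $s\in[u_K,v_K)$ is missing from $[u'_K,v'_K)$ only if $d_K>s$ or $\dist(z_K,\Sigma)\le s$. By the second formula in \eqref{eq:integrals}, the first possibility removes total measure at most $n-1$. For the second, the points $z_K$ of distinct $s$-groups lie on a line and are more than $s$ apart. At most two of them are within $s$ of a given point of $\Sigma$. Groups exist only for $s\ge\rho2^{-h}$, so this removes at most $2bh\ln2$. The first formula in \eqref{eq:integrals} now yields
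\[
 \sum_K\ell_K\ge\ln w(\cL)-n-2bh\ln2.
\]
Insert this in \eqref{eq:annuli} and use $1+\eta\le2$.
\end{proof}

\begin{lemma}[Number of families]\label{lem:count}
Put $\theta=\eta/4$ and $c_\theta=(1-2^{-\theta})^{-1}$. Summing over separated families with $n$ members,
\[
 \sum_{|\cL|=n}w(\cL)^{-1-2\theta}\le c_\theta\bigl(c_\theta^2\Lambda^{-\theta}\bigr)^{n-1}.
\]
\end{lemma}
\begin{proof}
The two expressions in \eqref{eq:weight} give
\[
 w(\cL)^{-1-2\theta}\le\Bigl(\frac{s_1}\rho\Bigr)^{1+\theta}
 \prod_{a<n}\Bigl(\frac{s_{a+1}}{g_a}\Bigr)^{1+\theta}\Bigl(\frac{s_a}{g_a}\Bigr)^\theta.
\]
Fix $I_a$ and sum the $a$th factor over $I_{a+1}$. Let $\bar g$ be the power of two with $\bar g\le g_a<2\bar g$. Then $\bar g\ge\Lambda s_a$ and $s_{a+1}=\bar g2^{-j}$ for some $j\ge0$. Given $\bar g$ and $j$, there are at most $2^j$ choices of $I_{a+1}$. The sum is therefore at most
\[
 \sum_{\bar g\ge\Lambda s_a}(s_a/\bar g)^\theta\sum_{j\ge0}2^{-j\theta}=c_\theta^2\Lambda^{-\theta}.
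\]
Apply this for $a=n-1,\ldots,1$. The remaining sum over $I_1$ is at most $\sum_{j\ge0}2^{-j\theta}=c_\theta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tree}]
Choose $\Lambda$ so that $C_1c_\theta^2\Lambda^{-\theta}\le1/2$. If $|\cT_h(S)|>m$, Lemma~\ref{lem:extract} finds a separated family in $\cT_h(S)$ of weight at least $2^{m/(2\Lambda+3)}$. With $c_1=\eta/(4\Lambda+6)$, Lemmas~\ref{lem:cost} and~\ref{lem:count} give
\begin{equation}\label{eq:truncated}
 \mu(|\cT_h(S)|>m)\le16^{bh}2^{-c_1m}\sum_{\cL}C_1^{|\cL|}w(\cL)^{-1-\eta/2}
 \le2C_1c_\theta\,16^{bh}2^{-c_1m}.
\end{equation}
Taking $h=\log_2\rho$ proves the first assertion.

Now assume (H3). For all $z$ and $r\ge1$,
\begin{equation}\label{eq:onebox}
 \mu(S\cap J(z,r)\ne\varnothing)\le C(r/R)^\eta.
\end{equation}
Indeed, we may assume that $r$ is small compared with $t_0=R/(3C_0)$. A path between the terminals has an endpoint outside $B(z,t_0)$. The annulus with radii $r,t_0$ is therefore a guard unless it contains an open path from $B(z,r+1)$ to the complement of $B(z,t_0-1)$. Apply (H1) and Lemma~\ref{lem:guards}.

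Next we bound the mass of trees reaching depth $h$. Put $t=\rho2^{-\theta h}$. We may assume that $h$ is large enough that $M\rho2^{-h}<t$. By (H2) and Lemma~\ref{lem:guards}, the depth-$h$ intervals with $\dist(z_I,\Sigma)\ge t$ contribute at most
\[
 2^hC_0\bigl(M2^{-(1-\theta)h}\bigr)^{1+\eta}\le C2^{-\eta h/2}.
\]
For each of the others, $J_I\subseteq J(z,2t)$ for some $z\in\Sigma$. By \eqref{eq:onebox}, they contribute at most $C2^{-\eta\theta h}$ together. Thus $\cT(S)$ reaches depth $h$ with mass at most $C2^{-\eta\theta h}$.

Take $h=\lfloor c_1m/(8b)\rfloor$. If $h\le\log_2\rho$, add the last bound to \eqref{eq:truncated}. Otherwise apply \eqref{eq:truncated} at the full depth $\log_2\rho<h$. Both cases give $C2^{-cm}$.
\end{proof}

\section{Connectivity across an averaged cut}\label{sec:trace}

Let $A$ be a $k$-sided cut with polygonal boundary $\Pi$. After a small perturbation that leaves $A$ unchanged, no vertex of $G$ lies on $\Pi$ and no corner of $\Pi$ lies on an edge of $G$. Every meeting of an edge with $\Pi$ is then a transversal crossing. Cover $\Pi\cap B(o,R)$ by at most $k$ half-open segments of length $\rho$, one for each side that meets this square.

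Fix $m\ge0$ and put $K=k(m+1)$. Let $\tau$ be a forest consisting of one rooted tree of at most $m$ intervals for each segment. Let $f_\tau$ be the sum of the Fourier terms of $f$ whose supports have exactly these trees. Let $\cF$ be the set of maximal intervals, in each segment, that do not belong to $\tau$. Then $|\tau|\le K$ and $|\cF|\le K$. Every point of a segment lies in a member of $\cF$ or in a unit-length member of $\tau$. Put
\[
 \cW=\bigcup_{I\in\cF}B(z_I,M|I|),\qquad W=V\cap\cW.
\]
A support has forest $\tau$ exactly when it avoids $W$ and meets $J_I$ for every $I\in\tau$. Hence
\begin{equation}\label{eq:ftau}
 f_\tau=\prod_{I\in\tau}(\Id-\E_{J_I})\,\E_Wf.
\end{equation}
Write $\|\cdot\|_*$ for the trace norm across the cut $A$, that is, the sum of the singular values.

\begin{lemma}[Averaged cut]\label{lem:trace}
There is an absolute constant $C_2$ such that $\|\E_Wf\|_*\le C_2^K$.
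\end{lemma}
\begin{proof}
Let $\Gin$ consist of the vertices and edges of $G$ lying entirely inside $\Pi$. Its random vertices form $A$. A \emph{boundary vertex} is a vertex $v$ of $\Gin$ incident to an edge of $G$ that is not in $\Gin$. Choose such an edge, and follow it from $v$ to its first point $\pi(v)$ on $\Pi$. By transversality these stubs are pairwise disjoint.

Call $v$ \emph{regular} if $\pi(v)$ lies in some $I\in\cF$, and fix such an interval $I(v)$. Then $v\in B(z_{I(v)},2|I(v)|)\subseteq\cW$. The other boundary vertices are \emph{exceptional}. Each lies within $3/2$ of the center of a unit member of $\tau$, so there are at most $49K$ of them.

Fix a configuration $\xi$ on $W$, and let $f^\xi$ be $f$ with these coordinates frozen. A \emph{piece} is an open cluster of the subgraph of $\Gin$ induced on $\cW$ that contains a regular vertex. It is \emph{long} if it has a $\Gin$-neighbor outside $\cW$. The pieces are determined by $\xi$. A piece that is not long is a whole open cluster of $\Gin$, whatever the remaining states. Let $n_\xi$ be the number of long pieces, and choose a regular vertex in each one.

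Given also a configuration on $A\setminus W$, call these chosen vertices and all open exceptional vertices \emph{ports}. Form a message recording:
\begin{enumerate}[label=(\alph*)]
\item the states of the exceptional vertices;
\item the partition of the ports into open clusters of $\Gin$;
\item for each port, which of $\partial_1,\partial_2$ its cluster in $\Gin$ meets;
\item whether some open cluster of $\Gin$ meets both terminals.
\end{enumerate}
Every open boundary vertex is a port or lies in a piece. Therefore $\xi$ and the message determine the open boundary vertices and all their connections in $\Gin$, to one another and to the terminals. A path in $G$ can enter or leave $\Gin$ only at a boundary vertex. It follows that $f^\xi$ is a function of the message and of the coordinates outside $A$. Its rank is at most the number of possible messages.

Distinct clusters of $\Gin$, with the stubs of their ports attached, are disjoint connected sets in the closed polygon. The partition in (b) is thus noncrossing in the cyclic order of the points $\pi(v)$. There are at most $4^j$ noncrossing partitions of $j$ points. The number of messages is consequently at most $2\cdot2^{49K}16^{n_\xi+49K}$. Since $\|f^\xi\|_2\le1$, Cauchy--Schwarz bounds the trace norm by the square root of the rank:
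\begin{equation}\label{eq:frozen}
 \|f^\xi\|_*\le2^{123K}4^{n_\xi}.
\end{equation}

It remains to average over $\xi$. A long piece with port $v$ and $I=I(v)$ contains an open path from $B(z_I,2|I|)$ to the complement of $B(z_I,(M-1)|I|)$. By (H1) and \eqref{eq:M}, such a path exists with probability at most $1/8$. Different pieces supply vertex-disjoint paths. For prescribed integers $(n_I)_{I\in\cF}$, the van den Berg--Kesten inequality \cite{BK} therefore bounds the probability that exactly $n_I$ long pieces are assigned to each $I$ by $\prod_I8^{-n_I}$. Hence
\[
 \E\,4^{n_\xi}\le\prod_{I\in\cF}\sum_{j\ge0}2^{-j}\le2^K.
\]
The function $\E_Wf$ is the average of $f^\xi$. The triangle inequality and \eqref{eq:frozen} finish the proof.
\end{proof}

\begin{theorem}[Arm criterion for low rank]\label{thm:criterion}
Let $f$ be a connection function on a network of size $R$ satisfying \textup{(H1)} and \textup{(H2)}. There are $C,\gamma>0$, depending only on $C_0,\eta,b,k$, such that every $k$-sided cut satisfies
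\[
 e_A(f,D)\le CR^{4b}D^{-\gamma}\qquad(D\ge1).
\]
If \textup{(H3)} holds, the factor $R^{4b}$ can be omitted.
\end{theorem}
\begin{proof}
The operation $\E_J=\E_{J\cap A}\E_{J\setminus A}$ composes a kernel with an orthogonal projection on each side. It does not increase the trace norm. Thus \eqref{eq:ftau} and Lemma~\ref{lem:trace} give $\|f_\tau\|_*\le(2C_2)^K$. There are at most $4^m$ rooted binary trees with at most $m$ vertices. The sum $g$ of all the admissible $f_\tau$ therefore satisfies
\[
 \|g\|_*\le(8C_2)^{k(m+1)}.
\]
The difference $f-g$ consists of the supports for which some segment has a tree of size greater than $m$. Proposition~\ref{prop:tree} gives $\|f-g\|_2^2\le kCR^{4b}2^{-cm}$, without the factor $R^{4b}$ under (H3). Also,
\[
 e_A(g,D)\le\sigma_{D+1}(g)\|g\|_*\le\|g\|_*^2/D.
\]
By \eqref{eq:tail},
\[
 e_A(f,D)\le2\|f-g\|_2^2+2(8C_2)^{2k(m+1)}D^{-1}.
\]
Take $m=\lfloor\ln D/(4k\ln(8C_2))\rfloor$.
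\end{proof}

\section{Arm inputs for the two regimes}\label{sec:inputs}

We use three known estimates. In both regimes there are $c,C,\eta>0$ such that the following hold for $1\le r<t\le cR$, uniformly in the location and the parameter profile.
\begin{enumerate}[label=(\alph*)]
\item An open arm crosses an annulus with radii $r,t$ with probability at most $C(r/t)^\eta$. This follows from the RSW estimates; see \cite[Section~2.2]{GPS} and \cite[Section~3]{Nolin}.
\item Four alternating arms cross this annulus with probability at most $C(r/t)^{1+\eta}$. For square-lattice bonds this is Garban's bound \cite[Appendix~B]{SS}. For critical triangular sites it follows from the exponent $5/4$ \cite{SW}, and \cite[Theorem~27]{Nolin} transfers it to regime (ii).
\item Three alternating arms cross a half-plane annulus with radii $r,t$ with probability at most $C(r/t)^{1+\eta}$. The half-plane may have any direction and may be enlarged by a fixed lattice distance. This is \cite[Lemma~5.1]{Sh}, where it is derived by reflection from the six-arm bound. At criticality, in lattice directions, the exponent is $2$ \cite[equation~(4.12)]{GPS}.
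\end{enumerate}
Changes of the radii by bounded factors only change $C$.

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Let $G$ consist of the vertices whose tiles meet $Q$, and of the lattice edges whose two tiles meet each other within $Q$. The terminals are the tiles meeting the left and right sides. This is a network of size $R$, and $f$ is a connection function. Hypothesis (H3) follows from the aspect-ratio bound.

Estimate (a) gives (H1) for $t\le cR$. If $t>4R$ and $r\le t/2$, the event in (H1) is empty, since $G$ has diameter at most $2R$. The other cases follow by monotonicity in $t$ and an increase of the constant.

For (H2), let $\Sigma$ be the set of corners of $Q$, and let $1\le r<t\le\dist(z,\Sigma)$. We may assume that $t/r$ is large and that $J(z,r)\ne\varnothing$. Then $t\le2R$. Put $t'=c't$, with $c'>0$ small. Two adjacent sides of $Q$ cannot both meet $B(z,3t')$, since their common corner would then lie in this square. Two opposite sides cannot both meet it, by the aspect-ratio bound. Set
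\[
 d=\min\bigl\{t',\max\{r,\dist(z,\partial Q)\}\bigr\}.
\]

Suppose that the configuration on $J(z,t)\setminus J(z,r)$ is not a guard. For some exterior configuration, opening $J(z,r)$ produces an open left--right crossing, while closing it produces a closed top--bottom crossing. As usual, this gives four alternating arms from a bounded neighborhood of $B(z,r)$ to the four sides; see \cite[Section~4]{GPS}, or \cite[Lemma~4.2]{Sh} for the tile details. The four arms cross the annulus about $z$ with radii $r+O(1)$ and $d-O(1)$. If $d<t'/10$, let $y$ be a point of $\partial Q$ nearest to $z$. The arms to the three sides not containing $y$ cross the half-plane annulus about $y$ with radii $3d+O(1)$ and $t'$.

These two arm events depend on disjoint subsets of $J(z,t)\setminus J(z,r)$. In particular, they do not involve the chosen exterior configuration. Estimates (b) and (c), with annuli of bounded ratio omitted, give
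\[
 \beta(z;r,t)\le C(r/d)^{1+\eta}(d/t')^{1+\eta}\le C'(r/t)^{1+\eta}.
\]
Thus (H2) holds, and Theorem~\ref{thm:criterion} applies.
\end{proof}

\section{Sampling and information at each resolution}\label{sec:proofs}

\subsection{Crossing events}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Order the $n=O(R^2)$ coordinates by height, and from left to right within a row. Every initial segment is cut off by a staircase with one step, so it is a six-sided cut. Apply Proposition~\ref{prop:sweep} with $q=2$ and the bases $(1,\chi_i)$. By Theorem~\ref{thm:rank},
\[
 \Delta\le nC_6D^{-\gamma_6}+4nD^{3/2}T^{-1/2}.
\]
The choices
\[
 D=\bigl\lceil(8C_6n/\delta^2)^{1/\gamma_6}\bigr\rceil,\qquad
 T=\bigl\lceil(32n/\delta^2)^2D^3\bigr\rceil
\]
give $\Delta\le\delta^2/4$. Output a sample of $\nu_\varphi$. By convexity of total variation, its unconditional law is within $\delta/2$ of the spectral law, which leaves room for rounding. Each evaluation of $f$ is a graph search costing $O(R^2)$ operations.
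\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scales}]
Order the $n=N^2$ cells row by row, and let $V_i$ be the coordinates in the $i$th cell. Each $V_1\cup\dots\cup V_i$ is a six-sided cut; shift its staircase slightly down and to the left to avoid the tile centers. Let $q$ be the least power of two with $q\ge4n/\delta$. Form the function $F$ of Lemma~\ref{lem:alphabet}, and apply Proposition~\ref{prop:sweep} to it with Walsh bases. Draw $s$ from $\nu_\varphi$ and output $\{i:s_i\ne0\}$.

By these two results, Theorem~\ref{thm:rank} and Jensen's inequality, the total variation error is at most
\[
 \frac nq+\Bigl(nC_6D^{-\gamma_6}+2nqD^{3/2}T^{-1/2}\Bigr)^{1/2}.
\]
This is at most $\delta/2$ for $D$ and $T$ polynomial in $N/\delta$. An evaluation of $F$ is one evaluation of $f$. Drawing the lists takes $O(qR^2)$ site states, and the remaining work does not depend on $R$.
\end{proof}

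\begin{proof}[Proof of Corollary~\ref{cor:information}]
Regard $f$ as a pure state of two systems, indexed by $A$ and $V\setminus A$. Measuring both in the Fourier basis gives $(\cS_f\cap A,\cS_f\setminus A)$. The first measurement leaves the second system in an ensemble of pure states, whose average has eigenvalues $\sigma_j^2$. Holevo's bound \cite{Holevo} states that the mutual information between the label of such an ensemble and the outcome of any measurement is at most the entropy of the average state. This is the first inequality.

For the second, compare $(\sigma_j^2)$ with the probability vector $1/(j(j+1))$. Gibbs' inequality gives
\[
 \sum_j\sigma_j^2\log_2\frac1{\sigma_j^2}\le\sum_j\sigma_j^2\log_2\bigl(j(j+1)\bigr)
 \le1+2\sum_{l\ge0}e_A(f,2^l).
\]
The last series is bounded by Theorem~\ref{thm:rank}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:matrix}]
Put $\delta'=(\delta/(10n))^2$, and run the sweep in the proof of Theorem~\ref{thm:main} with $\Delta\le\delta\,\delta'^2/2$. With probability at least $1-\delta/2$, Markov's inequality gives $1-\langle f,\varphi\rangle^2\le\delta'^2$. On this event $\min_\pm\|f\pm\varphi\|_2^2\le2\delta'^2$, and \eqref{eq:mps} proves the first assertion.

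On the same event $\TV(\nu_\varphi,\nu_f)\le\delta'$. An optimal coupling and Fano's inequality show that the two entropies differ by at most $n\delta'+2\sqrt{\delta'}\le\delta/2$. If $s$ has law $\nu_\varphi$, then $-\log_2\nu_\varphi(s)$ is computable from \eqref{eq:mps} and has mean $H(\nu_\varphi)$. It exceeds $n+u$ with probability at most $2^{-u}$, so its second moment is $O(n^2)$. By Chebyshev's inequality, an average of $O(n^2\delta^{-3})$ samples has error at most $\delta/2$ with probability at least $1-\delta/2$.
\end{proof}

\subsection{The one-arm event}

\begin{proposition}[Radial spectrum]\label{prop:radial}
In either critical model, let $f$ be the indicator that the origin is joined by an open path to the boundary of $[-R/2,R/2]^2$. Then $\cS_f$ can be sampled classically within total variation distance $\delta$ in $(R/\delta)^C$ operations.
\end{proposition}
\begin{proof}
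Hypothesis (H1) holds as before. Let $\Sigma$ consist of the origin and the four corners. Suppose that a box away from $\Sigma$ can change $f$. Opening it produces an open path from the origin to the boundary, and closing it produces a closed circuit about the origin. These give four alternating arms in the interior. Near a side, the open arm from the origin and the two closed arms give three alternating half-plane arms. The computation of Section~\ref{sec:inputs} therefore proves (H2) with $b=5$.

Theorem~\ref{thm:criterion} gives $e_A(f,D)\le CR^{20}D^{-\gamma}$ for six-sided cuts. By RSW, $\|f\|_2^2\ge R^{-C}$. Polynomial choices of $D$ and $T$ in Proposition~\ref{prop:sweep} thus achieve $\sqrt\Delta/\|f\|_2\le\delta/2$.
\end{proof}

\section{Scope and open questions}\label{sec:scope}

The argument uses planarity, a positive one-arm exponent, and pivotal exponents greater than one, in the interior and along the sides. It needs no exact exponent, which is why it covers the square lattice. The algorithm sees the model only through random configurations and evaluations of $f$. All the geometry is in the proof that a polynomial value of $D$ suffices.

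Three questions remain. First, the exponent $\gamma_k$ produced here is very small, so the proved running time is not a practical one. The true decay rate of the singular values across a line is unknown to us. Second, the cost is polynomial in $1/\delta$. We do not know whether exact sampling is possible in expected polynomial time. Third, the spectral sample of a critical triangular-site square has only $R^{3/4+o(1)}$ points on average, and it is natural to ask for a sampler whose cost is of that order.

\begin{thebibliography}{99}
\bibitem{AA} S.~Aaronson and A.~Ambainis, \emph{Forrelation: a problem that optimally separates quantum from classical computing}, arXiv:1411.5729.
\bibitem{BBK} A.~Bakshi, J.~Bostanci, W.~Kretschmer, Z.~Landau, J.~Li, A.~Liu, R.~O'Donnell and E.~Tang, \emph{Learning the closest product state}, arXiv:2411.04283.
\bibitem{BKS} I.~Benjamini, G.~Kalai and O.~Schramm, \emph{Noise sensitivity of Boolean functions and applications to percolation}, Publ. Math. IH\'ES \textbf{90} (1999), 5--43.
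\bibitem{BK} J.~van den Berg and H.~Kesten, \emph{Inequalities with applications to percolation and reliability}, J. Appl. Probab. \textbf{22} (1985), 556--569.
\bibitem{BV} E.~Bernstein and U.~Vazirani, \emph{Quantum complexity theory}, SIAM J. Comput. \textbf{26} (1997), 1411--1473.
\bibitem{Cramer} M.~Cramer et al., \emph{Efficient quantum state tomography}, Nat. Commun. \textbf{1} (2010), 149.
\bibitem{GPS} C.~Garban, G.~Pete and O.~Schramm, \emph{The Fourier spectrum of critical percolation}, Acta Math. \textbf{205} (2010), 19--104.
\bibitem{Holevo} A.~S. Holevo, \emph{Bounds for the quantity of information transmitted by a quantum communication channel}, Probl. Inf. Transm. \textbf{9} (1973), 177--183.
\bibitem{LS} N.~Linial and A.~Shraibman, \emph{Lower bounds in communication complexity based on factorization norms}, Random Structures Algorithms \textbf{34} (2009), 368--394.
\bibitem{Nolin} P.~Nolin, \emph{Near-critical percolation in two dimensions}, Electron. J. Probab. \textbf{13} (2008), 1562--1623.
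\bibitem{Os} I.~V. Oseledets, \emph{Tensor-train decomposition}, SIAM J. Sci. Comput. \textbf{33} (2011), 2295--2317.
\bibitem{SS} O.~Schramm and S.~Smirnov, \emph{On the scaling limits of planar percolation}, with an appendix by C.~Garban, Ann. Probab. \textbf{39} (2011), 1768--1814.
\bibitem{Sh} Y.~Shmalo, \emph{Entropy and singularity of spectral and pivotal sets in planar percolation}, arXiv:2609.15388.
\bibitem{SW} S.~Smirnov and W.~Werner, \emph{Critical exponents for two-dimensional percolation}, Math. Res. Lett. \textbf{8} (2001), 729--744.
\bibitem{VC} F.~Verstraete and J.~I. Cirac, \emph{Matrix product states represent ground states faithfully}, Phys. Rev. B \textbf{73} (2006), 094423.
\bibitem{Vidal} G.~Vidal, \emph{Efficient classical simulation of slightly entangled quantum computations}, Phys. Rev. Lett. \textbf{91} (2003), 147902.
\end{thebibliography}
\end{document}
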